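\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\lcm}{lcm}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\OO{\mathcal{O}}

\begin{document}

\title{Birationally superrigid Fano varieties of higher index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a birationally rigid complex Fano variety need not have Fano index 1. Every quasi-smooth hypersurface of degree 60 in $\PP^5(5,9,10,11,12,15)$ is a birationally superrigid terminal Fano fourfold of index 2, and there are examples of index 2 in every higher dimension. Every positive integer is the index of a birationally superrigid Fano variety, and the index can grow doubly exponentially with the dimension.
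\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex Fano variety of Picard number 1 with $\Q$-factorial terminal singularities. Its \textit{Fano index} is
$$q(X):=\max\{q\in\Z_{>0} : -K_X\sim qH \text{ for some Weil divisor } H\}.$$
The variety $X$ is \textit{birationally rigid} if it is not birational to any other Mori fiber space. It is \textit{birationally superrigid} if, in addition, every birational self-map of $X$ is an automorphism. The first examples were the smooth quartic threefolds of Iskovskikh and Manin \cite{IM}. Many more are now known, in all dimensions from 3 on \cite{Cheltsov, CSZ, DGO}. To our knowledge, every example in the literature has index 1, and it has been an open question whether rigidity forces this.

There is a simple reason to expect that it does. If $-K_X\sim qH$ and $|kH|$ contains a pencil for some $k<q$, then the members of the pencil are uniruled, and the relative minimal model program produces a second Mori fiber space. A rigid variety of higher index must therefore have very few sections of low degree. We look for one among weighted projective hypersurfaces whose weights are all large, and find that the answer to the question is negative.

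\begin{theorem}
\label{main}
\begin{enumerate}
\item For every $n\geq 4$, there is a birationally superrigid Fano $n$-fold of index $2$. For $n=4$, every quasi-smooth hypersurface
$$X_{60}\subset\PP^5(5,9,10,11,12,15)$$
is an example.
\item For every $q\geq 1$ and every $n\geq 18q+10$, there is a birationally superrigid Fano $n$-fold of index $q$.
\item For every $n\geq 18$, there is a birationally superrigid Fano $n$-fold of index greater than $2^{2^{(n-17)/2}}$.
\end{enumerate}
\end{theorem}

Earlier work pointed the other way. Corti--Pukhlikov--Reid and Cheltsov--Park proved that quasi-smooth terminal Fano threefold hypersurfaces of index 1 are birationally rigid \cite{CPR,CP}. Abban, Cheltsov, and Park proved the converse: no such hypersurface of index at least 2 is rigid \cite{ACP}. Duarte Guerreiro extended the converse to complete intersections of codimension 2 \cite{DG}; see \cite{CDG} for higher codimension and \cite{DGO} for a survey. All our examples are quasi-smooth hypersurfaces, so by \cite{ACP} the bound $n\geq 4$ in part (1) is optimal in that class. They have quotient singularities, and $H$ is not Cartier. Our results say nothing about whether a \textit{smooth} Fano variety of index at least 2 can be rigid.

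The main difficulty is that the divisorial extractions from a terminal quotient singularity are not classified in dimension 4 or more. We avoid the need for a classification by dividing the exceptional divisors $E$ over $X$ according to their log discrepancy $A(E)$. When the weights are large, mobile linear systems have large log canonical thresholds, and this excludes every $E$ with $A(E)\geq 2$ as a maximal singularity. The divisors with $A(E)<2$ are finitely many monomial ones, indexed by terms in the Reid--Tai criterion, and they can be tested one at a time. The outcome is a numerical criterion for superrigidity, Theorem \ref{criterion}.

The estimate of log canonical thresholds combines a multiplicity bound of Johnson and Koll\'ar \cite{JK} with an inequality of Corti \cite{Corti00} and de Fernex--Ein--Musta\c{t}\u{a} \cite{dFEM04}. Such thresholds were used to prove superrigidity of smooth hypersurfaces in \cite{dFEM03}. In part (3), we take from Esser, Totaro, and Wang \cite{ETW} the technique of obtaining terminal singularities by repeating weights built from Sylvester's sequence.

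The same estimates also give rationally connected varieties whose nontrivial Galois covers, and the fibers of whose rational fibrations, are all of general type (Theorem \ref{covers}).

\section{Preliminaries on Weighted Projective Hypersurfaces}

We work over $\C$ and use the terminology of \cite{KM}. For a prime divisor $E$ over $X$, we write $A(E)$ for the log discrepancy, which is the discrepancy plus 1. The fractional part of a real number $x$ is $\{x\}$. In a list of weights, $a^{(k)}$ stands for $k$ copies of $a$.

Superrigidity will be proved by the Noether--Fano inequality, in the following form \cite{Corti95, Cheltsov}. A linear system is \textit{mobile} if it has positive dimension and no fixed component.

\begin{theorem}
\label{NF}
Let $X$ be a $\Q$-factorial terminal Fano variety of Picard number $1$. Suppose that
$$\lambda\ord_E\mathcal{M}\leq A(E)-1$$
for every exceptional prime divisor $E$ over $X$ and every mobile linear system $\mathcal{M}$ on $X$, where $\lambda$ is defined by $\lambda\mathcal{M}\sim_{\Q}-K_X$. Then $X$ is birationally superrigid.
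\end{theorem}

Fix $n\geq 3$ and positive integers $a_0\leq\cdots\leq a_{n+1}<d$ with
$$q:=a_0+\cdots+a_{n+1}-d>0.$$
Let $F\in\C[x_0,\ldots,x_{n+1}]$ be homogeneous of degree $d$, where $x_i$ has degree $a_i$, and put $R=\C[x_0,\ldots,x_{n+1}]/(F)$. We assume that $X=\{F=0\}\subset\PP(a_0,\ldots,a_{n+1})$ is \textit{quasi-smooth}: the gradient of $F$ vanishes nowhere on $U=\{F=0\}\setminus 0\subset\mathbb{A}^{n+2}$. Then $X=U/\Gm$.

Call a rational number $\theta\in(0,1)$ a \textit{twist} if $e^{2\pi i\theta}\in\Gm$ fixes some point $p\in U$. Choose $j$ with $(\partial F/\partial x_j)(p)\neq 0$. Then $(d-a_j)\theta$ is an integer, and the $x_i$ with $i\neq j$ are \'etale coordinates on $U$ near $p$. So the Reid--Tai sum of $e^{2\pi i\theta}$ at $p$ is
\begin{equation}
\label{agedef}
\age(\theta):=\sum_{i\neq j}\{a_i\theta\}=\sum_{i=0}^{n+1}\{a_i\theta\}-\{d\theta\}.
\end{equation}
The denominator $r$ of a twist divides some weight. If $r$ divides $d$, then it divides at least two weights. Indeed, $r$ then divides $a_j$. If it divided no other weight, then $p$ would lie on the $x_j$-axis, and Euler's formula would give $F(p)\neq 0$.

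\textit{For the rest of this section, assume that every twist has age greater than $1$.} Then $\Gm$ acts freely on $U$ outside a subset of codimension at least 2. The variety $X$ has cyclic quotient singularities, which are terminal by the Reid--Tai criterion \cite[Theorem 4.11]{Reid}, and $-K_X=\OO_X(q)$ \cite[section 6.14]{IF}. An isolated hypersurface singularity of dimension at least 4 is factorial \cite[XI, Corollaire 3.14]{SGA2}. So $R$ is a unique factorization domain and $\Cl(X)=\Z\cdot\OO_X(1)$. Thus $X$ is a $\Q$-factorial terminal Fano variety of Picard number 1 and index $q$.

We begin with the estimate of log canonical thresholds. The bound on multiplicities in its proof is a form of \cite[Proposition 11]{JK}.

\begin{lemma}
\label{lct}
Let $h\in\{1,2\}$, and let $\mathfrak{a}\subset R$ be generated by a regular sequence of $h$ homogeneous elements of degree $k$. At every point $p\in U$,
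$$\lct_p(\mathfrak{a})\geq\frac{h}{k}\left(\frac{a_0\cdots a_h}{d}\right)^{1/h}.$$
\end{lemma}

\begin{proof}
Let $Z\subset\mathbb{A}^{n+2}$ be the complete intersection of codimension $h+1$ defined by $F$ and $\mathfrak{a}$. Take the initial ideal of its ideal with respect to a monomial order refining the ordinary (unweighted) degree, and let $Z_0$ be the resulting monomial scheme. The top-dimensional cycle of $Z_0$ has the form
$$\sum_{|I|=h+1}m_I\,[\,x_i=0 \text{ for } i\in I\,].$$
The schemes $Z$ and $Z_0$ have the same ordinary affine Hilbert function, so the ordinary degree of $Z$ is $\sum m_I$. Since the ideal of $Z$ is weighted homogeneous, they also have the same weighted Hilbert series, namely $(1-z^d)(1-z^k)^h/\prod_i(1-z^{a_i})$. Comparing leading terms at $z=1$ gives $\sum m_I\prod_{i\in I}a_i=dk^h$. Hence the multiplicity $\mu$ of $Z$ at any point satisfies
$$\mu\leq\sum m_I\leq\frac{dk^h}{a_0\cdots a_h}.$$

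We may assume that $p\in Z$. Let $S\subset U$ be a general affine-linear section through $p$ of dimension $h$. It is smooth at $p$. Since $Z$ is Cohen--Macaulay, $\mathfrak{a}\OO_{S,p}$ is a parameter ideal of multiplicity $\mu$. A zero-dimensional ideal of multiplicity $\mu$ on a smooth germ of dimension $h$ has log canonical threshold at least $h/\mu^{1/h}$ \cite{dFEM04}; for $h=2$, see also \cite[Theorem 3.1]{Corti00}. Finally, $\lct_p(\mathfrak{a})\geq\lct_p(\mathfrak{a}\OO_S)$ by the restriction theorem \cite[section 9.5]{Lazarsfeld}.
\end{proof}

To use this, we lift divisors over $X$ to valuations on $U$. Log discrepancies are extended linearly to positive rational multiples of divisorial valuations. For a nonzero homogeneous $g\in R$, let $D_g$ be the $\Q$-Cartier Weil divisor on $X$ that it defines.

\begin{lemma}
\label{lift}
Let $E$ be a prime divisor over $X$.
\begin{enumerate}
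\item There is a positive rational multiple $v$ of a divisorial valuation on $U$ such that $A_U(v)=A(E)$ and $v(g)=\ord_E D_g$ for all nonzero homogeneous $g\in R$. Its center $W$ is the preimage of the center of $E$.
\item Suppose that $E$ is exceptional and $A(E)<2$. Then there is a twist $\theta$ such that $A(E)=\age(\theta)$ and $W$ is a component of the fixed locus of $e^{2\pi i\theta}$. If $\partial F/\partial x_j$ does not vanish identically on $W$, then $v$ is the monomial valuation along $W$ with $v(x_i)=\{a_i\theta\}$ for $i\neq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $i$ so that $X_i=\{x_i\neq 0\}$ meets the center of $E$, and let $V=U\cap\{x_i=1\}$. The map $V\to X_i=V/\mu_{a_i}$ is finite and \'etale in codimension 1. Choose a divisor $E'$ over $V$ lying above $E$, with ramification index $m$. Then $A_V(E')=mA(E)$, as in \cite[Proposition 5.20]{KM}. The action map $V\times\Gm\to U\cap\{x_i\neq 0\}$ is finite and \'etale. So the restriction $v$ of $\frac{1}{m}\ord_{E'\times\Gm}$ to $\C(U)$ satisfies (1).

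For (2), choose a quotient $f$ of homogeneous elements of $R$ with $\deg f=1$, and let $\theta=\{v(f)\}$. Since $v$ takes integer values on $\C(X)^*$, we have $v(g)\equiv\theta\deg g\pmod{\Z}$ for homogeneous $g$. Also $K_X\sim -qD_f$, and a canonical divisor on a resolution of $X$ has integer coefficients. Therefore
\begin{equation}
\label{cong}
A(E)\equiv q\theta\pmod{\Z}.
\end{equation}

Suppose that $\theta=0$. The ideal of $W$ is generated by homogeneous elements, and each has value at least 1. Since $U$ is smooth, this gives $A_U(v)\geq\operatorname{codim}W\geq 2$, a contradiction.

So $\theta\neq 0$. We have $v(x_i)\geq\{a_i\theta\}$ for all $i$, and hence $x_i$ vanishes on $W$ whenever $a_i\theta\notin\Z$. Thus $e^{2\pi i\theta}$ fixes $W$ pointwise and $\theta$ is a twist. For $j$ as in the statement, the divisor $\prod_{i\neq j}x_i=0$ has simple normal crossings near the generic point of $W$. It is log canonical there, so
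$$2>A_U(v)\geq\sum_{i\neq j}v(x_i)\geq\sum_{i\neq j}\{a_i\theta\}=\age(\theta)>1.$$
By \eqref{agedef} and \eqref{cong}, $A_U(v)-\age(\theta)$ is an integer. Hence both weak inequalities are equalities. In particular, $v$ has log discrepancy 0 with respect to a reduced simple normal crossing divisor. Such a valuation is monomial along a stratum of the divisor \cite[section 5]{JM}. Here the stratum is locally given by $x_i=0$ for those $i\neq j$ with $a_i\theta\notin\Z$, which is the fixed locus of $e^{2\pi i\theta}$.
\end{proof}

For a vector $u=(u_0,\ldots,u_{n+1})$ of nonnegative numbers, give the monomial $\prod x_i^{b_i}$ the \textit{$u$-order} $\sum b_iu_i$. The $u$-order of a nonzero polynomial $G$ is the least $u$-order of its terms, and $G_u$ is the sum of the terms of that order.

\begin{lemma}
\label{initial}
Let $v$ be as in Lemma \ref{lift}(2), and put $u_i=v(x_i)$ for all $i$. If $F_u$ is irreducible, then every nonzero $g\in R$ of degree $k$ satisfies
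$$v(g)\leq k\max_i\,(u_i/a_i).$$
\end{lemma}

\begin{proof}
Consider the homomorphism $\varphi\colon\C[x_0,\ldots,x_{n+1}]\to\operatorname{gr}_vR$ sending each $x_i$ to its initial form. Its kernel is a prime ideal containing $F_u$. Since $v$ is monomial in the \'etale coordinates $x_i$ with $i\neq j$, the map $\varphi$ is injective on the subring generated by those $n+1$ variables. So the kernel has height 1, and it equals $(F_u)$.

There are finitely many monomials of degree $k$. So among the homogeneous polynomials representing $g$, we can choose one, $G$, of largest $u$-order. If $G_u=F_uQ$ for some polynomial $Q$, then $G-FQ$ would be a representative of larger $u$-order. Thus $\varphi(G_u)\neq 0$, which means that $v(g)$ is the $u$-order of $G$. Every monomial of degree $k$ has $u$-order at most $k\max(u_i/a_i)$.
\end{proof}

We need two situations in which $u$ is determined by $\theta$ and $F_u$ is irreducible. Let $r$ be the denominator of $\theta$.

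\smallskip
\noindent\textbf{Type I:} \textit{$r$ divides $d$ and at least three weights.} Let $F_0$ be the restriction of $F$ to the linear subspace fixed by $e^{2\pi i\theta}$. The derivatives $\partial F/\partial x_i$ with $r\nmid a_i$ vanish on that subspace, so the gradient of $F_0$ vanishes nowhere on $\{F_0=0\}\setminus 0$. The subspace has dimension at least 3, so $F_0$ is irreducible. It is not a scalar multiple of a variable, since $d>a_{n+1}$. Hence $W=\{F_0=0\}\setminus 0$, we have $u_i=\{a_i\theta\}$ for all $i$, and $F_u=F_0$.

\smallskip
\noindent\textbf{Type II:} \textit{$r$ does not divide $d$, it divides exactly one weight $a_i$, and condition $(*)$ below holds.} Here $W$ is the punctured $x_i$-axis. By quasi-smoothness, $F$ has a term $\beta x_i^bx_j$ with $\beta\neq 0$ and $j\neq i$. Then $u_l=\{a_l\theta\}$ for $l\neq j$. Put $G=F|_{x_j=0}$. On $U$, the functions $x_j$ and $G$ differ by a unit along $W$, so $u_j$ is the $u$-order of $G$. Therefore $F_u=\beta x_i^bx_j+G_u$. This is irreducible provided that
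\begin{equation}
\text{some term of $G_u$ does not involve $x_i$.}\tag{$*$}
\end{equation}

For a twist $\theta$ of type I or II, put $\rho(\theta)=\max_i(u_i/a_i)$.

\begin{theorem}
\label{criterion}
Let $X$ be a quasi-smooth hypersurface as above, all of whose twists have age greater than $1$. Suppose that there is a number $\tau$ with $1<\tau\leq 2$ such that:
\begin{enumerate}
\item[(a)] $4(\tau-1)^2\,a_0a_1a_2\geq\tau^2dq^2$;
\item[(b)] every twist $\theta$ with $\age(\theta)<\tau$ is of type I or II and satisfies $q\rho(\theta)\leq\age(\theta)-1$.
\end{enumerate}
Then $X$ is a birationally superrigid Fano variety of index $q$.
\end{theorem}

\begin{proof}
Let $\mathcal{M}\subset|\OO_X(k)|$ be mobile and let $E$ be an exceptional divisor over $X$, with lift $v$. By Theorem \ref{NF}, it suffices to show that $(q/k)\ord_E\mathcal{M}\leq A(E)-1$.

Suppose that $A(E)\geq\tau$. Two general members of $\mathcal{M}$ have no common component, so their equations $g_1,g_2$ form a regular sequence in $R$. By Lemma \ref{lct} and (a),
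$$\frac{q}{k}\ord_E\mathcal{M}\leq\frac{q}{k}\min(v(g_1),v(g_2))\leq\frac{q}{2}\sqrt{\frac{d}{a_0a_1a_2}}\;A(E)\leq\frac{\tau-1}{\tau}A(E)\leq A(E)-1.$$

Suppose that $A(E)<\tau$. By Lemma \ref{lift}, $v$ is associated to a twist $\theta$ with $\age(\theta)=A(E)$. By Lemma \ref{initial} and (b), we have $(q/k)\ord_E\mathcal{M}\leq q\rho(\theta)\leq A(E)-1$.
\end{proof}

\section{Proof of Main Results}

We apply Theorem \ref{criterion} to several families of weights, listed in Table \ref{summary}. When all weights divide $d$, the Fermat hypersurface $\sum x_i^{d/a_i}=0$ is quasi-smooth, so in that case examples exist.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}
\hline
Proposition & Dimension & Index & $\tau$ & Condition (a)\\
\hline
\ref{low} & $4,5,6$ & $2$ & $8/5$ & $9a_0a_1a_2\geq 64d$\\
\ref{middle} & $7,\ldots,13$ & $2$ & $2$ & $a_0a_1a_2\geq 4d$\\
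\ref{crt} & $n\geq 14$ & $2$ & $2$ & $a_0a_1a_2\geq 4d$\\
\ref{crt} & $n\geq 18q+10$ & $q$ & $2$ & $a_0a_1a_2\geq dq^2$\\
\ref{sylvester} & $n\geq 18$ & $>2^{2^{(n-17)/2}}$ & $3/2$ & $4a_0a_1a_2\geq 9dq^2$\\
\hline
\end{tabular}
\smallskip
\caption{The families used for Theorem \ref{main}.}
\label{summary}
\end{table}

\subsection{Index Two in Low Dimensions}

Consider the following hypersurfaces of dimensions 4, 5, 6, and 7. In each case the weights add up to $d+2$.
\begin{align*}
X_{60}&\subset\PP^5(5,9,10,11,12,15),\\
X_{84}&\subset\PP^6(7,9,10,11,14^{(2)},21),\\
X_{120}&\subset\PP^7(9,10,11,12,15^{(2)},20,30),\\
X_{180}&\subset\PP^8(9,10,12,15^{(2)},20^{(2)},36,45).
\end{align*}
In this subsection we label variables by their weights. Quasi-smooth examples of the first three are given by
\begin{align*}
F_{60}&=x_5^{12}+x_{11}^5x_5+x_{15}^4+x_9^5x_{15}+x_{10}^6+x_{12}^5,\\
F_{84}&=x_7^{12}+x_{11}^7x_7+x_{21}^4+x_9^7x_{21}+x_{14}^6+x_{10}^7x_{14}+y_{14}^6,\\
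F_{120}&=x_{10}^{12}+x_{11}^{10}x_{10}+x_{12}^{10}+x_9^{12}x_{12}+x_{15}^8+y_{15}^8+x_{20}^6+x_{30}^4.
\end{align*}
Indeed, each is a sum of polynomials $y^a$ and $y^a+z^by$ in disjoint sets of variables, and those have no critical point except the origin.

The denominator $r$ of a twist either divides $d$ and at least two weights, or divides some weight but not $d$. Table \ref{ages} lists all such $r>1$, with the ages computed from \eqref{agedef}. All of the ages are greater than 1.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.1}
\begin{tabular}[t]{|c|c|l|}
\hline
 & $r$ & $r\cdot\age(k/r)$\\
\hline
$X_{60}$ & 2 & 4\\
 & 3 & 5, 4\\
 & 5 & 7, 9, 6, 8\\
 & 9 & 11, 13, 17, 19, 23, 25\\
 & 11 & 24, 26, 17, 19, 21,\\
 & & 23, 25, 27, 18, 20\\
\hline
$X_{84}$ & 2 & 4\\
 & 3 & 8, 7\\
 & 5 & 12, 14, 11, 13\\
 & 7 & 9, 11, 13, 8, 10, 12\\
 & 9 & 20, 13, 17, 28, 32, 25\\
 & 10 & 22, 16, 34, 28\\
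 & 11 & 35, 37, 39, 19, 21,\\
 & & 34, 36, 16, 18, 20\\
 & 14 & 44, 34, 38, 32, 36, 26\\
\hline
\end{tabular}
\quad
\begin{tabular}[t]{|c|c|l|}
\hline
 & $r$ & $r\cdot\age(k/r)$\\
\hline
$X_{120}$ & 2 & 4\\
and & 3 & 5, 4\\
$X_{180}$ & 5 & 7, 9, 6, 8\\
 & 9 & 20, 22, 35, 19, 32, 34\\
\hline
$X_{120}$ & 4 & 14, 10\\
 & 6 & 20, 16\\
 & 10 & 22, 26, 24, 28\\
 & 11 & 35, 37, 17, 30, 32,\\
 & & 34, 36, 49, 29, 31\\
 & 15 & 47, 34, 38, 29, 46, 37, 41, 28\\
\hline
$X_{180}$ & 4 & 10, 10\\
 & 6 & 20, 22\\
 & 10 & 32, 36, 24, 28\\
 & 12 & 50, 34, 50, 34\\
 & 15 & 47, 49, 38, 44, 46, 52, 41, 43\\
 & 20 & 82, 66, 54, 58, 82, 86, 74, 58\\
\hline
\end{tabular}
\smallskip
\caption{Ages of all twists. In each row, $k$ runs in increasing order through the integers prime to $r$ with $0<k<r$.}
\label{ages}
\end{table}

\begin{proposition}
\label{low}
Every quasi-smooth fourfold $X_{60}$, the fivefold $\{F_{84}=0\}$, and the sixfold $\{F_{120}=0\}$ are birationally superrigid Fano varieties of index $2$.
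\end{proposition}

\begin{proof}
Take $\tau=8/5$. Condition (a) reads $4050\geq 3840$, $5670\geq 5376$, and $8910\geq 7680$ in the three cases. Table \ref{small} lists the twists of age less than $8/5$, read off from Table \ref{ages}. Its last two columns show that (b) holds, once we justify the types and the vectors $u$.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.1}
\begin{tabular}{|c|c|c|l|c|c|}
\hline
 & $\theta$ & Type & $r\cdot u$ & $2\rho(\theta)$ & $\age(\theta)-1$\\
\hline
$X_{60}$ & $2/3$ & I & $(1,0,2,1,0,0)$ & $2/15$ & $1/3$\\
 & $1/5$ & I & $(0,4,0,1,2,0)$ & $8/45$ & $2/5$\\
 & $3/5$ & I & $(0,2,0,3,1,0)$ & $6/55$ & $1/5$\\
 & $1/9$ & II & $(5,0,1,2,3,\mathbf{6})$ & $2/9$ & $2/9$\\
 & $2/9$ & II & $(1,0,2,4,6,\mathbf{12})$ & $8/45$ & $4/9$\\
 & $3/11$ & II & $(\mathbf{4},5,8,0,3,1)$ & $8/55$ & $6/11$\\
\hline
$X_{84}$ & $1/7$ & I & $(0,2,3,4,0,0,0)$ & $8/77$ & $2/7$\\
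 & $2/7$ & I & $(0,4,6,1,0,0,0)$ & $6/35$ & $4/7$\\
 & $4/7$ & I & $(0,1,5,2,0,0,0)$ & $1/7$ & $1/7$\\
 & $5/7$ & I & $(0,3,1,6,0,0,0)$ & $12/77$ & $3/7$\\
 & $2/9$ & II & $(5,0,2,4,1,1,\mathbf{6})$ & $10/63$ & $4/9$\\
 & $8/11$ & II & $(\mathbf{12},6,3,0,2,2,3)$ & $24/77$ & $5/11$\\
\hline
$X_{120}$ & $2/3$ & I & $(0,2,1,0,0,0,1,0)$ & $2/15$ & $1/3$\\
 & $1/5$ & I & $(4,0,1,2,0,0,0,0)$ & $8/45$ & $2/5$\\
 & $3/5$ & I & $(2,0,3,1,0,0,0,0)$ & $6/55$ & $1/5$\\
 & $3/11$ & II & $(5,\mathbf{8},0,3,1,1,5,2)$ & $8/55$ & $6/11$\\
\hline
\end{tabular}
\smallskip
\caption{Twists of age less than $8/5$. For type II, the entry $r\cdot u_j$ is in bold.}
\label{small}
\end{table}

In the rows with $r\in\{3,5,7\}$, the number $r$ divides $d$ and at least three weights. So these twists have type I, and $u_i=\{a_i\theta\}$.

In the rows with $r\in\{9,11\}$, only the weight $r$ is divisible by $r$. For $F_{84}$ and $F_{120}$, the variable $x_r$ appears in just one term, so $G$ does not involve it and $(*)$ holds. The $u$-order of $G$ is attained by $x_{14}^6$ in both such rows for $X_{84}$, and by $x_{15}^8$ for $X_{120}$. This gives the bold entries.

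Now let $F$ define any quasi-smooth $X_{60}$. Quasi-smoothness along the coordinate axes forces $F$ to contain the monomials $x_9^5x_{15}$, $x_{10}^6$, $x_{11}^5x_5$, and $x_{15}^4$. After adding a suitable linear combination of $x_5^3$ and $x_5x_{10}$ to the coordinate $x_{15}$, we may assume that $F$ contains neither $x_9^5x_5^3$ nor $x_9^5x_5x_{10}$. Every term of $G$ has $u$-order congruent to $60\theta$ modulo $\Z$.
\begin{itemize}
\item For $\theta=1/9$, the least possible order is $6/9$, and $x_{10}^6$ attains it.
\item For $\theta=2/9$, the only monomials of degree 60 and order $3/9$ not involving $x_{15}$ are the two that we removed. The next possible order is $12/9$, and $x_{10}^6$ attains it.
\item For $\theta=3/11$, the least possible order is $4/11$, and $x_{15}^4$ attains it.
\end{itemize}
In each case $(*)$ holds and $u_j$ is as listed.
\end{proof}

\begin{proposition}
\label{middle}
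For $7\leq n\leq 13$, there is a birationally superrigid Fano $n$-fold of index $2$.
\end{proposition}

\begin{proof}
Start with the weights of $X_{180}$. We may replace either copy of 20 by $10^{(2)}$, replace 36 by $12^{(3)}$, and replace 45 by $15^{(3)}$. These four operations raise the dimension by 1, 1, 2, and 2, so together they reach every dimension from 7 to 13. Let $X$ be a quasi-smooth hypersurface of degree 180 with the resulting weights, and take $\tau=2$. Condition (a) holds because $a_0a_1a_2\geq 9\cdot 10\cdot 10\geq 4\cdot 180$.

Every divisor greater than 1 of 10, 12, or 15 is already a denominator for $X_{180}$ in Table \ref{ages}, so no new twists appear. The ages do not decrease, since $m\{x\}\geq\{mx\}$ for positive integers $m$. Thus every twist of age less than 2 has denominator 3 or 5, is of type I, and has age at least $6/5$. For such a twist, $2\rho(\theta)\leq 2\cdot\frac{4}{5}\cdot\frac{1}{9}<\frac{1}{5}$. So (b) holds.
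\end{proof}

\subsection{Arbitrary Index}

With more variables, the Chinese remainder theorem lets us prescribe the index.

\begin{proposition}
\label{crt}
Let $c\geq 3$ be odd, let $(c_1,c_2,c_3)=(c,c+1,c+2)$, and put $e=c_1c_2c_3$. Let $1\leq q\leq e/c_3$. Choose integers $\ell\geq 0$ and $k_i>c_i$ with $k_ie/c_i\equiv q\pmod{c_i}$, and define the integer
$$M=\frac{k_1}{c_1}+\frac{k_2}{c_2}+\frac{k_3}{c_3}+\ell-\frac{q}{e}.$$
If $(e/c_3)^3\geq Meq^2$, then every quasi-smooth hypersurface of degree $Me$ in
$$\PP\big((e/c_3)^{(k_3)},(e/c_2)^{(k_2)},(e/c_1)^{(k_1)},e^{(\ell)}\big)$$
is a birationally superrigid Fano variety of index $q$.
\end{proposition}

\begin{proof}
The $c_i$ are pairwise coprime, so the congruences show that $M$ is an integer. We have $M>3$, all weights divide $e$, and the weights add up to $Me+q$. Every twist has the form $\theta=j/e$ with $0<j<e$, and
\begin{equation}
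\label{crtage}
\age(\theta)=k_1\{j/c_1\}+k_2\{j/c_2\}+k_3\{j/c_3\}.
\end{equation}
At least one term is nonzero, and each nonzero term is greater than 1.

Take $\tau=2$. Condition (a) is our hypothesis. If $\age(\theta)<2$, then exactly one term of \eqref{crtage} is nonzero, say $k_i\xi$ with $\xi=\{j/c_i\}\geq 1/c_i$. The denominator of $\theta$ divides all the weights other than $e/c_i$, so $\theta$ has type I. Moreover,
$$q\rho(\theta)=\frac{q\xi}{e/c_i}\leq\xi\leq(c_i+1)\xi-1\leq\age(\theta)-1.$$
So (b) holds.
\end{proof}

\subsection{Doubly Exponential Index}

Sylvester's sequence $2,3,7,43,1807,\ldots$ is given by $s_0=2$ and $s_m=s_0\cdots s_{m-1}+1$. It satisfies $\sum_{i<m}1/s_i=1-1/(s_m-1)$. As in \cite[Lemma 2.11 and section 3.2]{ETW}, we use each $s_i$ twice and bound ages from below by finding subsets of the weights whose contribution is an integer. The remaining fourteen weights are chosen to make the index large while keeping condition (a).

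\begin{proposition}
\label{sylvester}
Let $m\geq 3$, and let $n$ be $2m+12$ or $2m+13$. There is a birationally superrigid Fano $n$-fold of index $(s_m-1)/6$.
\end{proposition}

\begin{proof}
Put $t=2(s_m-1)$. This is a multiple of 12, and $t\geq 84$. It follows that
$$e:=\lcm(t,t+1,\ldots,t+4)=t(t+1)(t+2)(t+3)(t+4)/24.$$
Consider the following lists of divisors of $e$:
\begin{align*}
P&=(s_0,\ldots,s_{m-1}),\\
T&=\big(t(t+1),\ (t+1)(t+2),\ (t+2)(t+3),\ (t+3)(t+4),\ t+4\big),\\
V&=\big(t(t+2)/2,\ t+3,\ (t+1)(t+4)\big).
\end{align*}
(The last entry of $V$ divides $e$ because $3\mid t$, so that $t+1$ and $t+4$ are coprime.) The sums of the reciprocals of their entries are $1-2/t$, $1/t$, and $1/t+\epsilon$, respectively, where
$$\epsilon=\frac{1}{(t+1)(t+4)}-\frac{1}{(t+2)(t+3)}=\frac{2}{(t+1)(t+2)(t+3)(t+4)}.$$
Let $L$ be the concatenation of $P,P,T,T,V$ and the one-element list $(t)$. It has $2m+14$ entries, whose reciprocals add up to $2+\epsilon$. Let $X$ be a quasi-smooth hypersurface of degree $d=2e$ with weights $e/b$ for $b\in L$. Then $X$ has dimension $2m+12$, and
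$$q=\epsilon e=t/12=(s_m-1)/6.$$

Every twist has the form $\theta=j/e$ with $0<j<e$. For a list $B$, write $\sigma(B)=\sum_{b\in B}\{j/b\}$, so that $\age(\theta)=\sigma(L)$. The entries of $T$ have least common multiple $e$, so $\sigma(T)>0$. By the sums of reciprocals above, both
$$\sigma(P)+\sigma(T)+\{j/t\}\qquad\text{and}\qquad\sigma(P)+2\sigma(T)$$
are congruent to $j$ modulo $\Z$. So both are positive integers. The second gives $\sigma(P)+\sigma(T)\geq 1/2$, and adding the first gives $\age(\theta)\geq 3/2$.

Take $\tau=3/2$. Then (b) is vacuous. The largest entry of $L$ is $b=(t+3)(t+4)$, so
$$\frac{4a_0a_1a_2}{dq^2}\geq\frac{4(e/b)^3}{2e^3\epsilon^2}=\frac{(t+1)^2(t+2)^2}{2(t+3)(t+4)}>9.$$
Thus (a) holds.

For $n=2m+13$, replace one entry 2 of $L$ by two entries 4. This leaves $e$, $d$, $q$, and the largest entry unchanged, and it does not decrease any age. So the same argument applies.
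\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We start with (2). Given $n\geq 18q+10$, let $c$ be the largest odd integer with $6c+4\leq n$. Then $c\geq 3q$ and $n+2\leq 6c+17$. In Proposition \ref{crt}, choose each $k_i$ in its residue class with $c_i<k_i\leq 2c_i$. Their sum lies between $3c+6$ and $6c+6$, so $\ell:=n+2-\sum k_i$ satisfies $0\leq\ell\leq 3c+11$. Since $M<6+\ell$, we get $M\leq 3c+16\leq 9c$. Therefore
$$Meq^2\leq c^3e\leq c^3(c+1)^3=(e/c_3)^3,$$
and the proposition gives an $n$-fold of index $q$.

For (1), Propositions \ref{low} and \ref{middle} cover $4\leq n\leq 13$, and part (2) covers $n\geq 46$. In between, we use Proposition \ref{crt} with $q=2$. For $c=3$, its hypothesis is $M\leq 7$. The choice $(k_1,k_2,k_3,\ell)=(4,6,6,0)$ has $M=4$ and $n=14$. Increasing $\ell$ by 1, or some $k_i$ by $c_i$, increases $M$ by 1 and $n$ by 1, 3, 4, or 5. At most three such steps reach every $n$ with $14\leq n\leq 21$. For $c=5$, the hypothesis is $M\leq 32$. The choice $(k_1,k_2,k_3)=(6,10,8)$ has $M=4+\ell$ and $n=22+\ell$, which covers $22\leq n\leq 50$.

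For (3), apply Proposition \ref{sylvester} with $m=\lfloor(n-12)/2\rfloor\geq 3$. The numbers $q_m=(s_m-1)/6$ satisfy $q_3=7$ and $q_{m+1}=q_ms_m>q_m^2$. Hence $q_m>2^{2^{m-2}}\geq 2^{2^{(n-17)/2}}$.
\end{proof}

\section{Fibrations and Galois covers}

Pukhlikov showed that a general smooth Fano hypersurface of index 1 and dimension at least 5 has no nontrivial rationally connected rational Galois cover with abelian Galois group \cite{Pukhlikov}. Such a hypersurface still has pencils of Calabi--Yau divisors and Calabi--Yau double covers. Following his idea of bounding the singularities of the branch divisor, we show that sufficiently large weights rule out these as well.

\begin{theorem}
\label{covers}
There are rationally connected complex projective varieties $X$, of arbitrarily large dimension, with both of the following properties.
\begin{enumerate}
\item For every dominant rational map $X\dashrightarrow Z$ with $0<\dim Z<\dim X$, each component of a general fiber is of general type.
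\item Every nontrivial finite Galois extension of $\C(X)$ is the function field of a variety of general type.
\end{enumerate}
\end{theorem}

\begin{proof}
Use the weights of Proposition \ref{crt} with $c\geq 17$ odd, $q=1$, $\ell=0$, and $2c_i\leq k_i<3c_i$. Then $M\leq 8$. Let $X$ be a quasi-smooth hypersurface of degree $d=Me$. By \eqref{crtage}, every twist has age at least 2. So $X$ is a terminal Fano variety, and in particular it is rationally connected \cite{Zhang}. By Lemma \ref{lift}, $A(E)\geq 2$ for every exceptional divisor $E$ over $X$.

Put $\gamma=a_0a_1/(2d)$. Then $\gamma\geq c(c+1)/(16(c+2))>1$. Let $\Delta\sim_{\Q}\OO_X(\gamma)$ be any effective $\Q$-divisor. Then $K_X+\Delta$ is ample, and Lemma \ref{lct} with $h=1$ gives $\ord_E\Delta\leq A(E)/2$ for every prime divisor $E$ over $X$. So the log discrepancies of the pair $(X,\Delta)$ satisfy
\begin{equation}
\label{pair}
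A_{X,\Delta}(E)\geq 1/2\ \text{ if $E$ is a component of $\Delta$,}\qquad A_{X,\Delta}(E)\geq 1\ \text{ otherwise.}
\end{equation}

For (1), take $Z$ projective, and choose a resolution $\pi\colon Y\to X$ on which the map is a morphism $Y\to Z$. Let $D$ be the pullback to $Y$ of a general very ample divisor on $Z$. Choose $s>0$ with $\Delta:=s\,\pi_*D\sim_{\Q}\OO_X(\gamma)$. By \eqref{pair}, $K_Y+sD-\pi^*(K_X+\Delta)$ is effective, so $K_Y+sD$ is big. Its restriction to a component of a general fiber is big, and that restriction is the canonical class of the component.

For (2), let $f\colon Y\to X$ be a generically finite morphism from a smooth projective variety inducing the given extension. Let $B$ be the reduced branch divisor of the normalization of $X$ in $\C(Y)$. The punctured cone $U$ is simply connected \cite[Theorem 5.2]{Milnor}. So is the open set $U^\circ$ on which $\Gm$ acts freely, since its complement has codimension at least 2. Hence the smooth open set $U^\circ/\Gm\subset X$ is simply connected, and $B\neq 0$ by purity of the branch locus.

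Choose $s>0$ with $\Delta:=sB\sim_{\Q}\OO_X(\gamma)$. A prime divisor on $Y$ lies above some prime divisor $E$ over $X$, with some ramification index $m$. Its coefficient in $K_Y-f^*(K_X+\Delta)$ is $mA_{X,\Delta}(E)-1$. If $E$ is a component of $B$, then $m\geq 2$ because the extension is Galois. So all these coefficients are nonnegative by \eqref{pair}, and $K_Y$ is big.
\end{proof}

\end{document}
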